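\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Aspherical manifolds and K\"ahler groups with infinitely generated
outer automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\I{\mathcal{I}}
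\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\maketitle

\begin{abstract}
We show that the outer automorphism group of the fundamental group of a closed
aspherical manifold need not be finitely generated. In every dimension $n\geq4$
and for every $r\geq0$, it can be of type $F_r$ without being of type
$FP_{r+1}$. We then find a closed aspherical $4$--manifold that is a double
cover of manifolds of infinitely many homotopy types. We also construct a
K\"ahler group whose outer automorphism group is not finitely generated, and
one whose outer automorphism group is finitely generated but not finitely
presented.
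\end{abstract}

\section{Introduction}
\subsection{Background}
Let $M$ be a closed aspherical manifold. The homotopy classes of
self-homotopy-equivalences of $M$ form the group $\Out(\pi_1M)$. For a torus
this is $\GL(n,\Z)$, and for a surface it is the extended mapping class group.
Both are of type $F_\infty$, meaning that they have classifying spaces with
finitely many cells in each dimension.

The same holds for the other familiar classes of aspherical manifolds. For
orientable Haken $3$--manifolds it is a theorem of McCullough~\cite{mc91}, and
by geometrization the remaining orientable aspherical $3$--manifolds have
finite $\Out(\pi_1M)$. For word-hyperbolic $\pi_1M$ it follows from the work of
Rips--Sela~\cite{rs} and Levitt~\cite{levitt}. For virtually polycyclic
$\pi_1M$ it follows from the arithmeticity theorem of
Baues--Grunewald~\cite{bg}. Recently Fioravanti~\cite{fio} proved that
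$\Out(G)$ is finitely generated for every compact special group $G$.

Finite aspherical complexes behave differently: McCullough~\cite{mc80} and
Collins--Levin~\cite{cl} gave examples whose fundamental groups have infinitely
generated outer automorphism groups. The usual way to pass from such a complex
to a closed manifold is the reflection group trick of Davis, but that
construction gives no means of extending automorphisms. This leaves the
following question.

\begin{question}\label{q:main}
Is $\Out(\pi_1M)$ finitely generated for every closed aspherical manifold $M$?
Is it finitely generated for every compact K\"ahler manifold $M$?
\end{question}

We answer both parts in the negative. We know of no earlier counterexample to
either part, nor of a printed source for the question in exactly this form. The
closest printed questions that we know are those of Swarup and Rips on
nonpositively curved groups (see the introduction of~\cite{fio}). Our examples
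do not bear on those; see Section~\ref{se:closing}.

\subsection{Stabilizers of Euler classes}
All of our examples are central extensions.

\begin{definition}
Let $G$ be a group and let $e\in H^2(G;\Z)$. We write $E(G,e)$ for the central
extension of $G$ by $\Z$ with Euler class $e$, and $\Out(G)_e$ for the
stabilizer of $e$ in $\Out(G)$.
\end{definition}

If $G$ is the fundamental group of a closed aspherical manifold $B$, then
$E(G,e)$ is the fundamental group of a circle bundle over $B$, which is again
closed and aspherical. If $G$ also has trivial center, then $\Out(E(G,e))$ has
the same finiteness properties as $\Out(G)_e$ (Corollary~\ref{co:wells}).

\begin{example}
If $B$ is a closed orientable surface of genus at least two, then $\Out(G)_e$
has index at most two in $\Out(G)$, so nothing new occurs for circle bundles of
dimension three.
\end{example}

In the next dimension, $\Out(G)$ can move $e$ by translations along a line in
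$H^2(G;\R)$. The stabilizer is then commensurable with the kernel of a
homomorphism to $\Z$, and such kernels often have poor finiteness properties.

\subsection{Statement of Results}
Recall that every group is of type $F_0$, that $F_1$ and $FP_1$ both mean
finite generation, and that $F_2$ means finite presentability.

\begin{maintheorem}\label{mt:aspherical}
For all $n\geq4$ and $r\geq0$, there is a closed, orientable, smooth,
aspherical $n$--manifold $M$ such that $\Out(\pi_1M)$ is of type $F_r$ but not
of type $FP_{r+1}$.
\end{maintheorem}

By the results quoted above, the bound $n\geq4$ is sharp. The manifolds are
torus bundles over graph manifolds, and the finiteness properties come from the
groups of Stallings~\cite{stallings} and Bieri~\cite{bieri}. Day
(\cite{day}, Section~4.1) used a similar device in the automorphism group of a
right-angled Artin group: there a free group of transvections translates an
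alternating form, so that the stabilizer of the form is the kernel of a map to
an abelian group.

\begin{maintheorem}\label{mt:covers}
There is a closed, smooth, aspherical $4$--manifold $M$ that is a double cover
of infinitely many pairwise non-homotopy-equivalent manifolds. The group
$\Out(\pi_1M)$ has infinitely many conjugacy classes of involutions.
\end{maintheorem}

We tell the involutions apart by the method that Leary--Nucinkis~\cite{ln} used
for finite extensions of Bestvina--Brady groups: the relevant homomorphism to
$\Z$ vanishes on a centralizer.

\begin{maintheorem}\label{mt:kahler}
There are smooth complex projective surfaces $X_0$ and $X_1$ such that
$\Out(\pi_1X_0)$ is not finitely generated, and $\Out(\pi_1X_1)$ is finitely
generated but not of type $FP_2$.
\end{maintheorem}

This proof combines Mess's description of the genus two Torelli
group~\cite{mess} with the construction that Campana~\cite{campana} and
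Carlson--Toledo~\cite{ct} used to produce nilpotent K\"ahler groups.

\section{Background}
We collect the facts that we need about finiteness properties, central
extensions and $3$--manifolds. Say that two groups have the \emph{same
finiteness type} if, for each $k$, both or neither are of type $F_k$, and both
or neither are of type $FP_k$.

\begin{lemma}\label{le:type}
A group has the same finiteness type as any of its finite-index subgroups, and
as its quotient by any normal subgroup of type $F_\infty$.
\end{lemma}

For $FP_k$ this is in Bieri~\cite{bieri}, Section~2. It is elementary for $F_1$
and $F_2$, and for $k\geq2$ a group is of type $F_k$ exactly when it is of
types $F_2$ and $FP_k$.

\begin{theorem}[Stallings~\cite{stallings}, Bieri~\cite{bieri}]\label{th:sb}
Let $k\geq1$, and let $SB_k$ be the kernel of the homomorphism from a direct
product of $k$ free groups of rank two to $\Z$ that sends each of the $2k$
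basis elements to $1$. Then $SB_k$ is of type $F_{k-1}$ but not of type $FP_k$.
\end{theorem}

The next lemma is a special case of the exact sequence of Wells~\cite{wells}.

\begin{lemma}\label{le:wells}
Suppose $G$ has trivial center, and let $E$ be the central extension of $G$ by
an abelian group $A$ with class $\eta\in H^2(G;A)$. Then there is an exact
sequence
\[1\to\Hom(G,A)\to\Out(E)\to
\{(\alpha,\phi)\in\Aut(A)\times\Out(G)\mid\alpha_*\eta=\phi^*\eta\}\to1.\]
\end{lemma}

\begin{proof}
The center of $E$ is $A$, so each automorphism of $E$ induces a pair
$(\alpha,\phi)\in\Aut(A)\times\Aut(G)$. By the classification of central
extensions, a pair occurs exactly when $\alpha_*\eta=\phi^*\eta$. The
automorphisms inducing $(1,1)$ are the maps $y\mapsto y\,h(yA)$ with
$h\in\Hom(G,A)$. The group $\Inn(E)\cong G$ maps isomorphically onto
$1\times\Inn(G)$, and dividing by it gives the sequence.
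\end{proof}

\begin{corollary}\label{co:wells}
Suppose $G$ is finitely generated with trivial center, and $e\in H^2(G;\Z)$ has
infinite order. Then for each $d\geq0$, the group $\Out(E(G,e)\times\Z^d)$ has
the same finiteness type as $\Out(G)_e$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{le:wells} with $A=\Z^{d+1}$ and $\eta=e\otimes\epsilon$, where
$\epsilon$ is the first basis vector. Since $e$ has infinite order, the
equation $e\otimes\alpha(\epsilon)=\phi^*e\otimes\epsilon$ says that
$\alpha(\epsilon)=\pm\epsilon$ and $\phi^*e=\pm e$, with the same sign. The
pairs with positive sign form a subgroup of index at most two, isomorphic to
\[(\Z^d\rtimes\GL(d,\Z))\times\Out(G)_e.\]
The first factor and $\Hom(G,A)$ are of type $F_\infty$, so
Lemma~\ref{le:type} applies.
\end{proof}

Let $T$ be a torus embedded in a closed oriented $3$--manifold $B$, and let
$v\in H_1(T)$. Identify $T$ with $H_1(T;\R)/H_1(T;\Z)$. The \emph{twist along
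$T$ in the direction $v$} is the map given by $(p,t)\mapsto(p+tv,t)$ on a
collar $T\times[0,1]$ and by the identity elsewhere. It acts on $H_1(B)$ by
\[y\mapsto y\pm(y\cdot T)\,v,\tag{$*$}\]
where $y\cdot T$ is the intersection number and the sign does not depend
on~$y$.

\begin{theorem}[Waldhausen~\cite{wald}, Johannson~\cite{joh}, Corollary~27.6]
\label{th:joh}
Let $B$ be a closed orientable Haken $3$--manifold. Then $\Out(\pi_1B)$ is the
group of isotopy classes of homeomorphisms of $B$, and the twists along
incompressible tori generate a subgroup of finite index.
\end{theorem}

For a compact orientable surface $\Sigma$, we write $\Mod(\Sigma)$ for the
orientation-preserving mapping class group relative to the boundary. If
$\Sigma$ has negative Euler characteristic, then the kernel of
$\Mod(\Sigma)\to\Out(\pi_1\Sigma)$ is generated by the Dehn twists about the
boundary curves. The image is the pure mapping class group of the interior of
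$\Sigma$, which we denote by $\PMod(\Sigma)$. It is of type $F_\infty$. See
Farb--Margalit~\cite{fm} for background on mapping class groups.

\section{Circle bundles over graph manifolds}
In this section we prove Theorems~\ref{mt:aspherical} and~\ref{mt:covers}.

\subsection{The base}
Fix $m\geq2$. For $1\leq i\leq m$, let $\Sigma_i$ be an oriented sphere with
four boundary circles $a_i,b_i,c_i,d_i$. Let $\Sigma_0$ be an oriented sphere
with $2m$ boundary circles $u_1,v_1,\ldots,u_m,v_m$. Parametrize each boundary
circle by $S^1=\R/\Z$, compatibly with its orientation. The boundary tori of
the \emph{pieces} $V_i=\Sigma_i\times S^1$ then have coordinates $(p,\theta)$.

\begin{definition}
The manifold $B$ is obtained from $V_0,\ldots,V_m$ by the following gluings,
for $1\leq i\leq m$:
\begin{align*}
a_i\times S^1&\to b_i\times S^1,&(p,\theta)&\mapsto(\theta,p),\\
c_i\times S^1&\to u_i\times S^1,&(p,\theta)&\mapsto(\theta,p),\\
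d_i\times S^1&\to v_i\times S^1,&(p,\theta)&\mapsto(-\theta,-p).
\end{align*}
We call the resulting $3m$ tori the \emph{gluing tori}, and we write $A_i$ for
the one coming from $a_i\times S^1$. Let $G=\pi_1B$.
\end{definition}

Each gluing reverses orientation, so $B$ is a closed oriented graph manifold.
It is Haken and aspherical. No gluing matches fibers with fibers, so the gluing
tori form the JSJ decomposition of $B$. In particular, each incompressible
torus in $B$ is isotopic to $\gamma\times S^1$, for an essential or
boundary-parallel simple closed curve $\gamma$ in some $\Sigma_i$.

The group $\pi_1V_i$ is nonabelian, so it fixes no edge of the Bass--Serre tree
of this decomposition. It therefore fixes a unique vertex and is its own
normalizer. A central element of $G$ must then lie in the center of every
vertex stabilizer. The centers of adjacent vertex stabilizers meet trivially,
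so $G$ has trivial center.

Let $g\in H_1(B)$ be the class of the fiber of $V_0$, and let $f_i$ be the
class of the fiber of $V_i$ for $i\geq1$. The gluings give $a_i=f_i=b_i$,
$c_i=g$ and $d_i=-g$ in $H_1(B)$. Since $a_i+b_i+c_i+d_i=0$, we have:
\begin{equation}\label{eq:torsion}
2a_i=2f_i=0.
\end{equation}

\begin{lemma}\label{le:g}
The class $g$ has infinite order.
\end{lemma}

\begin{proof}
On $V_0$, take the class in $H^1(V_0;\Z)$ given by projection to the fiber. On
$V_i$ for $i\geq1$, take the class with value $1$ on $c_i$, value $-1$ on
$d_i$, and value $0$ on $a_i$, $b_i$ and the fiber. These classes agree on
every gluing torus. By Mayer--Vietoris they come from a class on $B$, and this
class has value $1$ on $g$.
\end{proof}

For $i\geq1$, choose a simple arc $\alpha_i$ in $\Sigma_i$ from the point $0$
of $a_i$ to the point $0$ of $b_i$. The arc $\alpha_i\times\{0\}$ closes up to
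a loop in $B$, whose homology class we call $x_i$. Let $t_i\subset\Sigma_i$ be
the simple closed curve that misses $\alpha_i$ and separates $a_i,b_i$ from
$c_i,d_i$. Choose a simple closed curve $s_i$ that meets $t_i$ twice and
separates $a_i,c_i$ from $b_i,d_i$. The Dehn twists $T_{s_i}$ and $T_{t_i}$
freely generate $\PMod(\Sigma_i)$. We have:
\begin{equation}\label{eq:s}
x_i\cdot A_i=\pm1,\qquad x_i\cdot(s_i\times S^1)=\pm1,\qquad
[s_i]=\pm(a_i+g).
\end{equation}

\subsection{The group generated by twists}
Let $D<\Out(G)$ be generated by the twists along incompressible tori. It has
finite index by Theorem~\ref{th:joh}. Let $K<D$ be generated by the twists
along the gluing tori. For $\phi\in\Mod(\Sigma_i)$, let $\hat\phi\in D$ be the
class of the map that is $\phi\times\mathrm{id}$ on $V_i$ and the identity
elsewhere.

\begin{lemma}\label{le:D}
The group $K$ is finitely generated and abelian, and there is an exact sequence
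\[1\to K\to D\stackrel{q}{\to}\prod_{i=0}^m\PMod(\Sigma_i)\to1\]
in which $q(\hat\phi)$ is the image of $\phi\in\Mod(\Sigma_i)$ in the $i$th
factor.
\end{lemma}

\begin{proof}
Twists along disjoint tori commute, and every incompressible torus can be
isotoped off the gluing tori. So $K$ is central in $D$ and is a quotient of
$\Z^{6m}$.

Next we show that $D$ is generated by $K$ and the elements $\hat\phi$. The
twist along $\gamma\times S^1\subset V_i$ in the direction $\gamma$ is
$\hat T_\gamma^{\pm1}$. The twist in the direction of the fiber has the form
$(p,\theta)\mapsto(p,\theta+h(p))$ for a map
$h\colon(\Sigma_i,\partial\Sigma_i)\to(S^1,0)$. Up to isotopy, such a
homeomorphism depends only on the class of $h$ in
$H^1(\Sigma_i,\partial\Sigma_i)\cong H_1(\Sigma_i)$, and this dependence is a
homomorphism. Since $\Sigma_i$ is planar, its homology is generated by boundary
curves, so this twist lies in $K$.

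Each element of $D$ preserves the conjugacy class of $\pi_1V_i$. Since
$\pi_1V_i$ is its own normalizer, restriction defines a homomorphism
$D\to\Out(\pi_1V_i)$. Dividing $\pi_1V_i$ by its center gives
$D\to\Out(\pi_1\Sigma_i)$. Let $q$ be the product of these maps. It kills $K$
and has the stated values on the $\hat\phi$, so its image is as claimed.

Any element of $D$ is a product $\kappa\hat\phi_0\cdots\hat\phi_m$ with
$\kappa\in K$ and $\phi_i\in\Mod(\Sigma_i)$. If it lies in $\ker q$, then each
$\phi_i$ is a product of boundary twists, and so each $\hat\phi_i$ lies in $K$.
\end{proof}

Now fix $k$ with $1\leq k\leq m$. Set $x=x_1+\cdots+x_k$, and let
$e\in H^2(B;\Z)=H^2(G;\Z)$ be the Poincar\'e dual of $x$. Since
$x\cdot A_1=\pm1$, the class $e$ has infinite order.

\begin{lemma}\label{le:chi}
The group $D$ fixes $g$, and there is a homomorphism $\chi\colon D\to\Z$ such
that
\[\phi_*x=x+\chi(\phi)\,g\quad\text{in }H_1(B;\Q)\]
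for all $\phi\in D$. Further, $\chi=\bar\chi\circ q$, where
$\bar\chi(T_{s_i})=\pm1$ and $\bar\chi(T_{t_i})=0$ for $1\leq i\leq k$, and
$\bar\chi$ vanishes on $\PMod(\Sigma_i)$ for $i=0$ and for $i>k$.
\end{lemma}

\begin{proof}
Each torus $\gamma\times S^1$ misses some fiber of $V_0$, so $D$ fixes $g$
by~$(*)$.

By Lemma~\ref{le:D}, the group $D$ is generated by the twists along gluing
tori, the twists along tori in $V_0$, and the elements $\hat T_{s_i}$ and
$\hat T_{t_i}$. Among the tori involved, only $A_i$ and $s_i\times S^1$ with
$i\leq k$ have nonzero intersection number with $x$. A twist along $A_i$
changes $x$ by a combination of $a_i$ and $f_i$, which vanishes rationally by
Equation~(\ref{eq:torsion}). By Equations~(\ref{eq:torsion}) and~(\ref{eq:s}),
the twist $\hat T_{s_i}$ with $i\leq k$ changes $x$ rationally by $\pm g$.

So each generator adds an integer multiple of $g$ to $x$. The class $g$ is
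fixed by $D$ and is nonzero in $H_1(B;\Q)$ by Lemma~\ref{le:g}. Hence $\chi$ is
a well-defined homomorphism with the stated values.
\end{proof}

\begin{proposition}\label{pr:stab}
The group $\Out(G)_e$ is of type $F_{k-1}$ but not of type $FP_k$.
\end{proposition}

\begin{proof}
Since $D$ preserves orientation, $D\cap\Out(G)_e$ is the stabilizer in $D$ of
the integral class $x$. This subgroup has finite index in $\Out(G)_e$. It also
has finite index in $\ker\chi$, because the torsion subgroup of $H_1(B)$ is
finite. By Lemmas~\ref{le:type} and~\ref{le:D}, the group $\Out(G)_e$ has the
same finiteness type as $\ker\bar\chi$.

For $i\leq k$, choose the sign so that $\bar\chi(T_{s_i}^{\pm1})=1$. Then
$T_{s_i}^{\pm1}$ and $T_{s_i}^{\pm1}T_{t_i}$ form a basis of $\PMod(\Sigma_i)$
on which $\bar\chi$ takes the value $1$. Therefore
\[\ker\bar\chi\cong SB_k\times\PMod(\Sigma_0)\times\prod_{i>k}\PMod(\Sigma_i).\]
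All factors after the first are of type $F_\infty$, and Theorem~\ref{th:sb}
finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:aspherical}]
Take $k=r+1$ and $m=r+2$. Let $M$ be the product of an $(n-4)$--torus with the
principal circle bundle over $B$ of Euler class $e$. This is a closed,
orientable, smooth, aspherical $n$--manifold with fundamental group
$E(G,e)\times\Z^{n-4}$. Now apply Corollary~\ref{co:wells} and
Proposition~\ref{pr:stab}.
\end{proof}

\subsection{Infinitely many free involutions}
In this subsection we take $m=2$ and $k=1$, so that $x=x_1$. We make the
choices in the construction of $B$ symmetric, as follows.

For $i=1,2$, give $\Sigma_i$ a reflection $\rho_i$ that fixes $\alpha_i$
pointwise and exchanges $c_i$ with $d_i$. Choose the boundary parametrizations
so that $\rho_i$ has the formula $p\mapsto-p$ on every boundary circle. Give
$\Sigma_0$ a rotation $\sigma$ of order two that exchanges each $u_i$ with
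$v_i$, and choose the parametrizations so that it has the formula $p\mapsto p$.
Define
\[\iota(p,\theta)=(\rho_i(p),-\theta)\text{ on $V_i$ for $i=1,2$},\qquad
\iota(p,\theta)=(\sigma(p),\theta)\text{ on $V_0$}.\]
These formulas respect the gluings. For instance, $(p,\theta)\in c_i\times S^1$
goes to $(-p,-\theta)\in d_i\times S^1$. These two points are glued to
$(\theta,p)\in u_i\times S^1$ and $(\theta,p)\in v_i\times S^1$ respectively.
So $\iota$ is an orientation-preserving involution of $B$, with $\iota_*x=x$
and $\iota_*g=g$. We use the same letter for its class in $\Out(G)$. This class
is nontrivial, since it induces $\rho_1$ in $\Out(\pi_1\Sigma_1)$.

\begin{lemma}\label{le:centralizer}
For each $j\in\Z$, the class $x+jg\in H_1(B;\Q)$ has a finite orbit under the
centralizer of $\iota$ in $\Out(G)$.
\end{lemma}

\begin{proof}
Since $D$ has finite index, Lemma~\ref{le:chi} reduces us to showing that
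$\chi(\phi)=0$ whenever $\phi\in D$ commutes with $\iota$. The value
$\chi(\phi)$ depends only on the component $\phi_1\in\PMod(\Sigma_1)$ of
$q(\phi)$, and $\phi_1$ commutes with $\rho_1$.

The extended mapping class group of the four-punctured sphere acts on slopes of
curves through $\PGL(2,\Z)$, and the free group $\PMod(\Sigma_1)$ acts
faithfully. The image of $\rho_1$ is an involution of determinant $-1$, so it
has two rational eigenlines. An element of $\PGL(2,\Z)$ commuting with it
permutes these lines and therefore has finite order. Hence $\phi_1=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:covers}]
For $j\in\Z$, let $L_j$ be a Hermitian line bundle on $B$ with first Chern
class dual to $x+jg$. Let $M_j$ be the unit circle bundle of
$L_j\otimes\iota^*L_j$. Its Euler class $e_j$ is dual to $2x+2jg$. By~$(*)$ and
Equations~(\ref{eq:torsion}) and~(\ref{eq:s}), one of the maps
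$\hat T_{s_1}^{\pm j}$ takes $2x$ to $2x+2jg$ in integral homology. So every
$M_j$ is diffeomorphic to $M=M_0$.

The formula $w\otimes w'\mapsto-w'\otimes w$ defines an involution $\iota_j$ of
$M_j$ covering $\iota$. Over a fixed point of $\iota$ it is multiplication by
$-1$, so $\iota_j$ acts freely. Set $N_j=M_j/\iota_j$.

Say that $j$ and $l$ are \emph{equivalent} if some isomorphism
$\pi_1M_j\to\pi_1M_l$ carries the outer class of $\iota_j$ to that of
$\iota_l$. Such an isomorphism preserves centers. It therefore induces an
element $\phi\in\Out(G)$ that commutes with $\iota$ and satisfies
$\phi^*e_l=\pm e_j$. By Poincar\'e duality, $\phi_*(x+jg)=\pm(x+lg)$ in
$H_1(B;\Q)$. So by Lemmas~\ref{le:g} and~\ref{le:centralizer}, every
equivalence class is finite. In particular, the $\iota_j$ give infinitely many
conjugacy classes of involutions in $\Out(\pi_1M)$.

Finally, suppose that infinitely many of the groups $\pi_1N_j$ are isomorphic
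to a single group. That group has only finitely many subgroups of index two, so
infinitely many of the subgroups $\pi_1M_j$ correspond to the same one. These
indices $j$ are all equivalent, which is impossible. Hence the $N_j$ represent
infinitely many homotopy types.
\end{proof}

\section{K\"ahler groups}
We now turn to Theorem~\ref{mt:kahler}. We first realize certain central
extensions by projective surfaces, and then we compute two stabilizers.

\subsection{Realizing central extensions}
We use the following form of the Lefschetz theorem.

\begin{theorem}[Goresky--MacPherson~\cite{gm}, Part~II, Section~1.2]
\label{th:gm}
Let $W$ be a smooth connected complex variety, and let $F\colon W\to\PP^N$ be a
morphism with finite fibers. If $\Lambda\subset\PP^N$ is a generic linear
subspace of codimension $c$, then $\pi_i(F^{-1}(\Lambda))\to\pi_i(W)$ is
bijective for $i<\dim W-c$.
\end{theorem}

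The next construction is the one applied to abelian varieties
in~\cite{campana} and~\cite{ct}.

\begin{proposition}\label{pr:join}
Let $Y$ be an aspherical smooth projective variety of dimension $n\geq2$, and
let $\ell$ be the first Chern class of a very ample line bundle $L$ on $Y$. Let
$e=\ell\times1-1\times\ell\in H^2(Y\times Y;\Z)$. Then $E(\pi_1(Y\times Y),e)$
is the fundamental group of a smooth projective surface.
\end{proposition}

\begin{proof}
Choose $n+1$ sections of $L$ with no common zero. They define a finite morphism
$f\colon Y\to\PP^n$. Let $\hat Y$ be the complement of the zero section in
$L^{-1}$. Then $f$ lifts to a $\C^*$--equivariant map
$\hat f\colon\hat Y\to\C^{n+1}-\{0\}$. Let $W$ be the quotient of
$\hat Y\times\hat Y$ by the diagonal action of $\C^*$. This is a smooth variety
of dimension $2n+1$. It is a principal $\C^*$--bundle over $Y\times Y$ with
Chern class $\pm e$, so $\pi_1W\cong E(\pi_1(Y\times Y),e)$.

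The morphism $F\colon W\to\PP^{2n+1}$ given by
$F([y,y'])=[\hat f(y):\hat f(y')]$ has finite fibers. A generic linear subspace
of codimension $n+1$ has the form $\Lambda=\{[w:Rw]\}$ with
$R\in\GL(n+1,\C)$. Its preimage $X$ is smooth of dimension $n$ by Bertini's
theorem. Projection identifies $X$ with the closed subvariety of $Y\times Y$
defined by $Rf(y)=f(y')$, so $X$ is projective. By Theorem~\ref{th:gm}, the
variety $X$ is connected and $\pi_1X\cong\pi_1W$. If $n>2$, generic hyperplane
sections cut $X$ down to a surface with the same fundamental group.
\end{proof}

\subsection{Stabilizers of correspondences}
Let $C$ be the smooth projective curve of genus two given by $y^2=z^5-1$. Let
$\zeta$ be its automorphism $(y,z)\mapsto(y,e^{2\pi i/5}z)$. Write $\Sp$ for
the symplectic group of $H_1(C)$, and let $\I$ be the kernel of the surjection
$\Mod(C)\to\Sp$.

A \emph{splitting} is an unordered decomposition of $H_1(C)$ as an orthogonal
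sum of two subgroups of rank two. The group $\Sp$ acts transitively on the set
$\mathcal S$ of splittings, with stabilizer $\SL(2,\Z)\wr\Z/2\Z$. Each
essential separating curve determines a splitting, and curves that determine
the same splitting lie in the same $\I$--orbit.

\begin{theorem}[Mess~\cite{mess}]\label{th:mess}
The group $\I$ is free. It has a basis of Dehn twists about separating curves,
with one curve for each element of the infinite set $\mathcal S$.
\end{theorem}

It follows that $H_1(\I)$ is the permutation module $\Z[\mathcal S]$ for $\Sp$,
and that $\I$ is the normal closure in $\Mod(C)$ of a single Dehn twist.
Define:
\begin{align*}
P_0&=\{(\phi_1,\phi_2,\phi_3)\in\Mod(C)^3\mid
\phi_{1*}=\phi_{2*}=\phi_{3*}\text{ and }\phi_{1*}\zeta_*=\zeta_*\phi_{1*}\},\\
P_1&=\{(\phi_1,\phi_2)\in\Mod(C)^2\mid\phi_{1*}=\phi_{2*}\}.
\end{align*}

\begin{lemma}\label{le:P0}
The group $P_0$ is not finitely generated.
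\end{lemma}

\begin{proof}
The quotient $C/\zeta$ is a sphere, so $\zeta_*$ fixes no nonzero vector. Hence
$H_1(C;\Q)$ is a one-dimensional vector space over the fifth cyclotomic field.
An element of $\Sp$ commuting with $\zeta_*$ is multiplication by an algebraic
integer $\lambda$ of this field. The adjoint of $\zeta_*$ under the
intersection form is $\zeta_*^{-1}$, so $\lambda\bar\lambda=1$. All conjugates
of $\lambda$ then have absolute value one, and $\lambda$ is a root of unity by
Kronecker's theorem. So the centralizer of $\zeta_*$ is finite, and $\I^3$ has
finite index in $P_0$. The lemma now follows from Theorem~\ref{th:mess}.
\end{proof}

\begin{lemma}\label{le:P1}
The group $P_1$ is finitely generated, but $H_2(P_1)$ is not.
\end{lemma}

\begin{proof}
The group $P_1$ is generated by the diagonal copy of $\Mod(C)$ and one element
$(T,1)$, where $T$ is a Dehn twist whose normal closure is $\I$.

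Consider the homology spectral sequence of $1\to\I\times\I\to P_1\to\Sp\to1$.
The group $E^2_{3,0}=H_3(\Sp)$ is finitely generated. By Shapiro's lemma, so is
\[E^2_{2,1}=H_2(\Sp;\Z[\mathcal S])^2\cong H_2(\SL(2,\Z)\wr\Z/2\Z)^2.\]
These are the only sources of differentials into $E_{0,2}$, and
$E^\infty_{0,2}$ embeds in $H_2(P_1)$. So it is enough to show that
$E^2_{0,2}$ is not finitely generated. Since $\I$ is free, we have
$H_2(\I\times\I)=\Z[\mathcal S\times\mathcal S]$. Therefore $E^2_{0,2}$ is free
abelian on the $\Sp$--orbits in $\mathcal S\times\mathcal S$.

A splitting determines, up to sign, the involution $J$ that is $1$ on one
summand and $-1$ on the other. The number $|\mathrm{tr}(JJ')|$ is an invariant
of the orbit of a pair of splittings. Take a symplectic basis
$p_1,q_1,p_2,q_2$ of $H_1(C)$. Let $J$ have the summand
$\langle p_1,q_1\rangle$, and let $J'$ have the summand
$\langle p_1+p_2,\,(j+1)q_1-jq_2\rangle$. Then $|\mathrm{tr}(JJ')|=4|j|$. Since
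$j$ is arbitrary, there are infinitely many orbits.
\end{proof}

\begin{lemma}\label{le:product}
For each $N\geq1$, the group $\Mod(C)^N$ has finite index in
$\Out(\pi_1(C^N))$.
\end{lemma}

\begin{proof}
The number of nontrivial coordinates of an element of $(\pi_1C)^N$ is the rank
of the center of its centralizer. So automorphisms preserve the set of elements
with exactly one nontrivial coordinate. Two such elements lie in the same
factor exactly when some third such element commutes with neither. Hence
automorphisms permute the factors, and the lemma follows from the
Dehn--Nielsen--Baer theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:kahler}]
Let $Y_0=C^3$ and $Y_1=C^2$, with coordinates $w_i$. Consider the divisors
\[\Delta_0=\{w_2=w_1\}+\{w_3=w_2\}+\{w_3=\zeta(w_1)\},\qquad
\Delta_1=\{w_2=w_1\}.\]
For $\nu=0,1$, let $H_\nu$ be the sum of one fiber of each coordinate
projection of $Y_\nu$. This divisor is ample, so $\Delta_\nu+NH_\nu$ is very
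ample for large $N$. Fix such an $N$, and let $\ell_\nu\in H^2(Y_\nu;\Z)$ be
the class of this divisor.

The product of the mapping class groups of the factors preserves the K\"unneth
decomposition of $H^2(Y_\nu;\Z)$ and acts trivially on the summands $H^2(C)$.
For each pair $i<j$, the divisor $\Delta_\nu$ has exactly one term of the form
$\{w_j=h(w_i)\}$. The component of $\ell_\nu$ in the corresponding summand
$H^1(C)\otimes H^1(C)$ is, up to sign and under Poincar\'e duality, the
endomorphism $h_*$ of $H_1(C)$. A tuple of mapping classes fixes this component
exactly when $\phi_{j*}h_*\phi_{i*}^{-1}=h_*$. So the stabilizer of $\ell_\nu$
is $P_\nu$.

Let $G_\nu=\pi_1(Y_\nu\times Y_\nu)$ and
$e_\nu=\ell_\nu\times1-1\times\ell_\nu$. By Lemma~\ref{le:product}, the group
$P_\nu\times P_\nu$ has finite index in $\Out(G_\nu)_{e_\nu}$.
Proposition~\ref{pr:join} gives a smooth projective surface $X_\nu$ with
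fundamental group $E(G_\nu,e_\nu)$. The group $G_\nu$ has trivial center and
$e_\nu$ has infinite order. So by Corollary~\ref{co:wells}, the group
$\Out(\pi_1X_\nu)$ has the same finiteness type as $P_\nu\times P_\nu$.

By Lemma~\ref{le:P0}, the group $P_0\times P_0$ is not finitely generated. By
Lemma~\ref{le:P1}, the group $P_1\times P_1$ is finitely generated and its
second homology is not, so it is not of type $FP_2$.
\end{proof}

\section{Closing Remarks}\label{se:closing}
None of our groups is CAT(0). In Section~3 the Euler class is nonzero on the
torus $A_1$, and in Section~4 it is nonzero on a product of two loops. So each
group contains a nonabelian torsion-free nilpotent subgroup. For graph
manifolds this cannot be avoided: by~$(*)$ and Theorem~\ref{th:joh}, a class
that vanishes on all incompressible tori has a stabilizer of finite index. We
do not know whether a CAT(0) group can have an infinitely generated outer
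automorphism group.

Theorem~\ref{mt:covers} concerns the number of conjugacy classes of finite
subgroups and says nothing about their orders. A bound on these orders is the
main hypothesis in the work of Daura Serrano~\cite{daura} on finite group
actions on aspherical manifolds.

\begin{question}
Is there a closed aspherical manifold $M$ such that $\Out(\pi_1M)$ has finite
subgroups of unbounded order?
\end{question}

Each group in Theorem~\ref{mt:kahler} is the fundamental group of a projective
surface, and also of a closed aspherical manifold, namely a circle bundle over
a product of curves. We have not found a single manifold with both properties.

\begin{question}
Is $\Out(\pi_1X)$ finitely generated for every aspherical compact K\"ahler
manifold $X$?
\end{question}

\begin{thebibliography}{99}
\bibitem{bg} O. Baues and F. Grunewald, \emph{Automorphism groups of
polycyclic-by-finite groups and arithmetic groups}, Publ. Math. IH\'ES
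\textbf{104} (2006), 213--268.

\bibitem{bieri} R. Bieri, \emph{Homological dimension of discrete groups},
2nd ed., Queen Mary College Mathematics Notes, 1981.

\bibitem{campana} F. Campana, \emph{Remarques sur les groupes de K\"ahler
nilpotents}, Ann. Sci. \'Ecole Norm. Sup. \textbf{28} (1995), 307--316.

\bibitem{ct} J. Carlson and D. Toledo, \emph{Quadratic presentations and
nilpotent K\"ahler groups}, J. Geom. Anal. \textbf{5} (1995).

\bibitem{cl} D. Collins and F. Levin, \emph{Automorphisms and Hopficity of
certain Baumslag--Solitar groups}, Arch. Math. \textbf{40} (1983), 385--400.

\bibitem{daura} J. Daura Serrano, \emph{Actions of large finite groups on
aspherical manifolds}, arXiv:2407.13602.

\bibitem{day} M. Day, \emph{Symplectic structures on right-angled Artin groups:
between the mapping class group and the symplectic group}, Geom. Topol.
\textbf{13} (2009), 857--899.

\bibitem{fm} B. Farb and D. Margalit, \emph{A primer on mapping class groups},
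Princeton University Press, 2012.

\bibitem{fio} E. Fioravanti, \emph{Generators for automorphisms of special
groups}, arXiv:2601.22789.

\bibitem{gm} M. Goresky and R. MacPherson, \emph{Stratified Morse theory},
Springer, 1988.

\bibitem{joh} K. Johannson, \emph{Homotopy equivalences of $3$--manifolds with
boundaries}, Lecture Notes in Math. 761, Springer, 1979.

\bibitem{ln} I. Leary and B. Nucinkis, \emph{Some groups of type VF}, Invent.
Math. \textbf{151} (2003), 135--165.

\bibitem{levitt} G. Levitt, \emph{Automorphisms of hyperbolic groups and graphs
of groups}, Geom. Dedicata \textbf{114} (2005), 49--70.

\bibitem{mc80} D. McCullough, \emph{Finite aspherical complexes with
infinitely-generated groups of self-homotopy-equivalences}, Proc. Amer. Math.
Soc. \textbf{80} (1980), 337--340.

\bibitem{mc91} D. McCullough, \emph{Virtually geometrically finite mapping
class groups of $3$--manifolds}, J. Differential Geom. \textbf{33} (1991),
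1--65.

\bibitem{mess} G. Mess, \emph{The Torelli groups for genus $2$ and $3$
surfaces}, Topology \textbf{31} (1992), 775--790.

\bibitem{rs} E. Rips and Z. Sela, \emph{Structure and rigidity in hyperbolic
groups I}, Geom. Funct. Anal. \textbf{4} (1994), 337--371.

\bibitem{stallings} J. Stallings, \emph{A finitely presented group whose
$3$--dimensional integral homology is not finitely generated}, Amer. J. Math.
\textbf{85} (1963), 541--543.

\bibitem{wald} F. Waldhausen, \emph{On irreducible $3$--manifolds which are
sufficiently large}, Ann. of Math. \textbf{87} (1968), 56--88.

\bibitem{wells} C. Wells, \emph{Automorphisms of group extensions}, Trans.
Amer. Math. Soc. \textbf{155} (1971), 189--194.
\end{thebibliography}

\end{document}
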